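\documentclass[12pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\AAA}{\mathcal A}
\newcommand{\Cm}{\mathsf C}
\newcommand{\Tm}{\mathsf T}
\newcommand{\ta}{\mathfrak a}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\allowdisplaybreaks[2]
\title[Solitary water waves over a slowly varying bottom]{Effective dynamics of solitary water waves over a slowly varying bottom}
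\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study solitary waves of the two-dimensional gravity water wave equations over a bottom of depth $d(hx)$, where $d$ may change by any fixed factor. For a wave of small fixed energy, any $S>0$ and small $h$, we prove that the solution exists up to time $S/h$. It stays within $O(\sqrt h)$ in Sobolev norms, and within $O(h)$ uniformly, of the solitary wave that has the initial energy and the local depth. This establishes Boussinesq's shoaling law for the full Euler equations. In the variables $z=hx$, $s=ht$ the rescaled remainder converges strongly in $L^2$ to a solution of the linear shallow water system with a point source at the crest. This limit consists of the trailing shelf and the reflected wave of the formal theory. A wave that has crossed a bar or a trench has lost an explicit positive amount of energy of order $h$, and the error $\sqrt h$ is optimal.
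\end{abstract}
\maketitle

\section{Introduction}
In the two-dimensional gravity water wave problem
\begin{equation}\label{euler}
\begin{gathered}
 \Delta\phi=0\quad\text{in }\Omega=\{-b(x)<\xi<\eta(t,x)\},\qquad
 \p_n\phi=0\quad\text{on }\xi=-b,\\
 \eta_t+\phi_x\eta_x=\phi_\xi,\qquad
 \phi_t+\tfrac12|\nabla\phi|^2+\eta=0\quad\text{on }\xi=\eta,
\end{gathered}
\end{equation}
a solitary wave is a single hump that travels without change of form over a flat bottom $b\equiv D$. Gravity is normalized to one, and there is no surface tension. For small $\ve>0$ there is such a wave with
\begin{equation}\label{kdv}
 c^2=\frac{D}{1-\ve^2},\qquad
 \eta\approx D\ve^2\sech^2\Big(\frac{\sqrt3\,\ve}{2D}(x-ct)\Big)
\end{equation}
\cite{FH,Beale}. Its speed exceeds the speed $\sqrt D$ of long linear waves.

We ask what happens to this wave when the depth changes by a definite factor over a very long distance. Boussinesq \cite{Bou} proposed in 1872 that it remains a solitary wave and keeps its energy. For a small wave this makes the height inversely proportional to the depth. Such a wave cannot also keep its mass. Formal expansions place the missing mass in a low shelf behind the crest and in a reflected wave \cite{Miles,KN80,KN85}. We prove both predictions for \eqref{euler}, for waves whose amplitude is small but independent of the slope of the bottom.

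\subsection{Conservative coordinates and the bottom}
Write $U=(\eta,v)^T$ with $v=\p_x[\phi(x,\eta(x))]$. The stream function solves
\begin{equation}\label{stream}
 \Delta\Psi=0\ \text{in }\Omega,\qquad \Psi=0\ \text{on }\xi=-b,\qquad
 \Psi_\xi-\eta_x\Psi_x=v\ \text{on }\xi=\eta .
\end{equation}
Its surface value $q=K(\eta,b)v$ is the volume flux, and $G=-\p_xK\p_x$ is the Dirichlet--Neumann operator. The surface value $(V,B)$ of the velocity $\mathbf u=(\Psi_\xi,-\Psi_x)$ is determined by
\begin{equation}\label{VB}
 V+\eta_xB=v,\qquad \eta_xV-B=q_x .
\end{equation}
Then \eqref{euler} is the pair of conservation laws
\begin{equation}\label{ww}
 U_t+\p_x\F(U,b)=0,\qquad
 \F(U,b)=\begin{bmatrix}q\\ \eta+\frac12v^2-\frac12(1+\eta_x^2)B^2\end{bmatrix}.
\end{equation}
The energy $H(U,b)=\frac12\int(\eta^2+vKv)\,dx$ is conserved. Its $L^2$ gradient in $U$ is $H'=\sigma\F$, where $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ \cite{Zak}.

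Fix a positive function $d$ with $d-1\in C_c^\infty((0,\infty))$, and take $b(x)=d(hx)$. The wave will start at $x=0$, where the bottom is flat. Put $d_-=\min d$ and $d_+=\max d$. The ratio $d_+/d_-$ is arbitrary.

\subsection{The effective equations}
We label the small solitary waves by $p=(E,D)$, where $E$ is the energy and $D$ the depth. The even profile $Q_p$ and the speed $c(p)$ satisfy
\begin{equation}\label{steady}
 \F(Q_p,D)=c(p)Q_p,\qquad H(Q_p,D)=E .
\end{equation}
Let $m(p)=\int Q_p\,dy$. Its components are the excess mass and the jump of the potential across the wave. Integration of \eqref{kdv} gives $E\sim\frac{8}{3\sqrt3}(\ve D)^3$. Hence, as $E\to0$ with $D\in[d_-,d_+]$,
\begin{equation}\label{smallE}
 \max_yQ_{p,1}=\frac{3E^{2/3}}{4D}\,(1+o(1)),\qquad m_1(p)=2E^{1/3}D\,(1+o(1)).
\end{equation}
Radiation of height $h$ and length $h^{-1}$ has mass of order one and energy of order $h$. One therefore expects the core to keep its energy $E_0$. In slow time $s=ht$ its scaled position should solve
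\begin{equation}\label{ode}
 A'=c(E_0,d(A)),\qquad A(0)=0 .
\end{equation}
We write $p_0(s)=(E_0,d(A(s)))$.

\subsection{The finite-time theorem}
\begin{theorem}[Effective dynamics]\label{thm:main}
Fix $d$ as above, an integer $k\ge0$ and $0<\nu<1/4$. There are an integer $N$ and a number $E_*>0$ with the following property. For each $0<E_0<E_*$ and $S>0$ there are $C,h_0>0$ such that, if $0<h<h_0$ and
\begin{equation}\label{data}
 \|(1+e^x)(U_0-Q_{(E_0,1)})\|_{H^{N+1}}\le h^2,
\end{equation}
then the solution of \eqref{ww} with datum $U_0$ exists in $L^\infty([0,S/h];H^N\times H^{N-1})$. There are $C^1$ functions $X(t)$ and $E(t)$ such that, with $p(t)=(E(t),d(hX(t)))$ and for $0\le t\le S/h$,
\begin{gather}
 |E(t)-E_0|+|hX(t)-A(ht)|+|\dot X(t)-A'(ht)|\le Ch,\label{main1}\\
 \|U(t)-Q_{p(t)}(\cdot-X(t))\|_{H^k}\le C\sqrt h,\qquad
 \|U(t)-Q_{p(t)}(\cdot-X(t))\|_{W^{k,\infty}}\le Ch.\label{main2}
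\end{gather}
\end{theorem}

Existence up to time $S/h$ is part of the conclusion, and no spectral hypothesis is made. The exponent $\nu$ enters only the description of the remainder. For this let $R_h(s,z)$ be $h^{-1}$ times the difference in \eqref{main2}, evaluated at $(t,x)=(s/h,z/h)$. Theorem~\ref{thm:shelf} shows that $R_h$ converges in $L^2_z$, at the rate $\sqrt h$, to the solution of
\begin{equation}\label{acoustic}
 \p_sR+\p_z(\Cm_{d(z)}R)=-\frac{d}{ds}m(p_0(s))\,\delta_{A(s)},\qquad R(0)=0,\qquad
 \Cm_D=\begin{pmatrix}0&D\\1&0\end{pmatrix}.
\end{equation}
The source moves faster than both characteristic families, so $R$ vanishes ahead of it. The right-moving part of $R$ is the shelf, and the left-moving part is the reflected wave.

\subsection{Two consequences}
\emph{The shoaling law.} By \eqref{main1}--\eqref{main2}, the height of the wave at slow time $s$ is $\max Q_{p_0(s),1}+O(h)$. By \eqref{smallE} its ratio to the initial height is
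\[
 \frac{1+o(1)}{d(A(s))}+O(h),
\]
where $o(1)$ refers to $E_0\to0$. This is Boussinesq's law. The mass released by the core is accounted for by $\int R_1(s,z)\,dz=m_1(p_0(0))-m_1(p_0(s))$.

\emph{Crossing a bar or a trench.} Suppose that $d\not\equiv1$ and that the wave has passed the support of $d-1$. The depth is then one again, and $R$ has total mass zero. Corollary~\ref{cor:loss} shows that the core has nevertheless lost the energy $h\EE_{\rm rad}+O(h^{2-\nu})$, with an explicit $\EE_{\rm rad}>0$. It also shows that the first bound in \eqref{main2} cannot be improved.

\subsection{Relation to previous work}
Grimshaw obtained the adiabatic law by multiple-scale expansions \cite{Gri70,Gri71}, and Johnson derived a variable-coefficient KdV equation for the problem \cite{Joh}. Kaup and Newell \cite{KaupNewell} and Knickerbocker and Newell \cite{KN80} described the shelf. Miles related the failure of mass conservation in the KdV model to a reflected wave \cite{Miles}, which was studied further in \cite{KN85}. These arguments are formal.

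Long-wave models for \eqref{euler} were justified over a flat bottom in \cite{Craig,SW}, and over variable bottoms in \cite{ASL,Chazel,Israwi}. See \cite{FM} for recent work on large-time existence. The time scales in those results are fixed by the amplitude. For waves of height $\ve^2$ the KdV scale is $\ve^{-3}$. The adiabatic regime is $h\ll\ve^3$, and a crossing then lasts an unbounded number of KdV time units. To our knowledge no earlier theorem follows a solitary wave of \eqref{euler} through such a crossing.

There are rigorous results for semilinear models. Holmer \cite{Holmer} and Mu\~noz \cite{Munoz} treated KdV-type solitons in slowly varying media. De Laire, Goubet, Mart\'inez, Mu\~noz and Poblete \cite{LGMMP} treated stable subsonic waves of the $abcd$ Boussinesq system, over a slowly varying bottom whose amplitude is also of order $h$. They obtained an error $O(\sqrt h)$ and suggested that this order is universal.

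Our starting point is the work of Holmer and Malik on gray Gross--Pitaevskii solitons \cite{HM}. They combine a modulated energy with local decay near the core. They then regard the core as a point source in two local conservation laws, with strength given by the rate of change of its two integrals. This yields a weak acoustic limit, and a lower bound $\sqrt h$ that persists when the core returns to its initial shape. Equation \eqref{acoustic} and Corollary~\ref{cor:loss} carry that idea over to water waves. Their estimates do not carry over, because the action of a pure gravity wave has infinitely many negative directions \cite{BonaSachs} and \eqref{ww} is quasilinear. We put the point-source field into the ansatz. The remaining error is then small enough to be controlled for a time $h^{-1}$ with a loss of derivatives.

Local decay comes from the linear stability theorem of Pego and Sun \cite{PS}, which is the main result that we import. Its combination with energy conservation follows Pego and Weinstein \cite{PW} and Friesecke and Pego \cite{FP}. We use the good unknown as in Lannes \cite{Lannes}, and a relative energy as in Dafermos \cite{Daf}. Recovering lost derivatives by a damping estimate is a device from the theory of viscous shocks \cite{MZ}. Lemma~\ref{lem:free} is a monotonicity formula in the spirit of Martel and Merle \cite{MM}. Its weight is built from the travel time of long waves, since over deeper water ahead these may be faster than the core.

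Section~\ref{sec:flux} proves local estimates for the flux, and Section~\ref{sec:waves} records the facts we need about solitary waves. Section~\ref{sec:high} gives the weighted energy estimates. Section~\ref{sec:shelf} constructs the approximate solution, and Section~\ref{sec:closure} proves Theorem~\ref{thm:main}. Section~\ref{sec:radiation} identifies the radiation and the energy loss.

\subsection{Disclosure on use of AI}
This paper, including its proofs, was written by the AI model Claude.

\section{The flux and its local estimates}\label{sec:flux}
The constant $C_0$ and the constants implicit in $\lesssim$ and $\simeq$ depend only on $d$ and $N$. The constants $C$ and $O(\cdot)$ may also depend on $E_0$ and $S$. No constant depends on $h$. We write $\langle f,g\rangle$ for the $L^2$ pairing, $\langle y\rangle=(1+y^2)^{1/2}$, and $\|f\|_{H^l_\mu}=\|e^{\mu y}f\|_{H^l}$.

\subsection{Local norms}
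A \emph{weight} is a smooth positive function $w$ with $|w^{(j)}|\le C_jw$ for all $j$. Its \emph{rate} is $\sup|w'/w|$. For small $\delta>0$ define
\[
 |f|_l(x)=\|e^{-\delta\langle\cdot-x\rangle}f\|_{H^l}.
\]
Inequalities between these functions hold pointwise in $x$. They are understood as follows: for each sufficiently small $\delta$ on the left, the inequality holds with some smaller $\delta$ on the right. We use a finite number of such steps, depending only on $N$. All values of $\delta$ are therefore at least some $\delta_0=\delta_0(d,N)>0$.

For weights of rate at most $\delta_0/2$, a partition of unity gives
\begin{equation}\label{loc1}
 \|wf\|_{H^l}^2\simeq\int w^2|f|_l^2\,dx,\qquad |wf|_l\lesssim w|f|_l,\qquad
 |\langle f,g\rangle|\lesssim\int|f|_{-l}\,|g|_l\,dx .
\end{equation}
We also have $|f(x)|\lesssim|f|_1(x)$ and $|fg|_l\lesssim|f|_l|g|_{\max(l,1)}$ for $l\ge0$. Since $l\mapsto|f|_l$ is increasing and logarithmically convex,
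\begin{equation}\label{tame}
 \prod_{i=1}^j|f|_{l_i}\lesssim|f|_{l_0}^{\,j-1}|f|_n
 \qquad\text{if }l_0<n\text{ and }\sum_i(l_i-l_0)_+\le n-l_0 .
\end{equation}
The same holds for $[U]_l=|\eta|_l+|v|_{l-1}$.

\begin{lemma}[The stream function]\label{lem:K}
Let $n\ge0$ be an integer, and let $(\eta,b)$ range over a bounded subset of $C_b^{n+2}$ with $\eta+b\ge d_-/2$. For weights of sufficiently small rate and $-\frac12\le l\le n+\frac12$,
\begin{gather}
 \|w\Psi\|_{H^{l+3/2}(\Omega)}\lesssim\|wv\|_{H^l},\label{K1}\\
 |d^jK[\gamma_1,\dots,\gamma_j]v|_{l+1}\lesssim|v|_l\prod_i|\gamma_i|_{n+3}\qquad(j\ge0).\label{K2}
\end{gather}
Here $d^jK$ is the $j$th derivative in $(\eta,b)$. Moreover $\langle Kv,v\rangle\simeq\|v\|_{H^{-1/2}}^2$, and $wGw^{-1}-G$ is bounded on $H^{1/2}$.
\end{lemma}

\begin{proof}
Flatten $\Omega$ by $\xi=-b+\hat\xi(\eta+b)$, with $0<\hat\xi<1$. Problem \eqref{stream} becomes
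\[
 \iint\mathbf A\nabla\Psi\cdot\nabla\varphi=\int v\,\varphi|_{\hat\xi=1}\,dx
 \qquad\text{for all }\varphi\text{ vanishing on }\hat\xi=0 .
\]
The matrix $\mathbf A$ is uniformly positive and is a smooth function of $(\hat\xi,\eta,b,\eta_x,b_x)$. The trace theorem gives the equivalence for $\langle Kv,v\rangle$.

With $\ell=w'/w$, the function $w\Psi$ solves the problem with datum $wv$ and bilinear form $\iint\mathbf A(\nabla-\ell\mathbf e_1)\Psi\cdot(\nabla+\ell\mathbf e_1)\varphi$. By Poincar\'e's inequality this form is coercive when $\|\ell\|_\infty$ is below a threshold fixed by the $C^1$ bound. Elliptic regularity gives \eqref{K1} when $l+\frac12$ is an integer, and interpolation gives the other cases. A further term $\iint\mathbf g\cdot\nabla\varphi$ on the right adds $\|w\mathbf g\|_{H^{l+1/2}}$ to the bound. The $j$th derivative of $\Psi$ solves such a problem, with $\mathbf g$ a sum of terms $d^i\mathbf A\,\nabla d^{j-i}\Psi$, $i\ge1$. Induction on $j$, with the weights $e^{-(j+1)\delta\langle\cdot-x\rangle}$, proves \eqref{K2}.

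Finally let $v\in H^{-1/2}$. The solutions with datum $v$ for the conjugated form and the original form both lie in $H^1$. Their difference solves the original problem with $\mathbf g\in H^1$ and an interior source in $L^2$, so it lies in $H^2$. Thus $wKw^{-1}-K$ maps $H^{-1/2}$ to $H^{3/2}$. Expanding $wGw^{-1}=-(\p_x-\ell)wKw^{-1}(\p_x-\ell)$ gives the last claim.
\end{proof}

The lemma defines $K$ on bounded functions, and on functions of slow exponential growth.

\subsection{Derivatives of the flux}
Let $\DD=\p_t+V\p_x$, and let $\ta=1+\DD B$ be the Taylor coefficient. Using \eqref{ww} to remove the time derivative, we regard $\ta$ as a function of $(U,b)$. Each of the maps $\Phi\in\{q,V,B,\F,\ta-1\}$ commutes with translations and satisfies $\Phi(0,b)=0$. By \eqref{K2} and \eqref{VB}, the first four lose at most three derivatives and the last loses at most seven. Thus, if $\sup_x|(U,b)|_{n+8}$ is bounded and $\eta+b\ge d_-/2$,
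\begin{equation}\label{smooth}
 |d^j\Phi[\gamma_1,\dots,\gamma_j]|_n\lesssim\prod_i|\gamma_i|_{n+8}\qquad(j\ge1).
\end{equation}
Since $\Phi(0,b)=0$, the bounds for $\Phi$ itself and for its derivatives in $b$ alone carry an extra factor $|U|_{n+8}$. We use \eqref{smooth} with Taylor's formula throughout.

Under a variation $(\dot\eta,\dot v)$ of $U$, the variation of $\Psi$ solves \eqref{stream} with datum $\dot v-(B\dot\eta)_x$. This gives the shape derivative formula \cite[Section~2]{PS}, and then the derivative of $\F_2$:
\begin{equation}\label{shape}
 \dot q=K\big(\dot v-(B\dot\eta)_x\big)+V\dot\eta,\qquad
 \dot\F_2=\dot\eta+V(\dot v-B\dot\eta_x)+B\dot q_x .
\end{equation}
The same computation of $\p_x\F_2$ shows that solutions satisfy
\begin{equation}\label{bern}
 \DD v-B\,\DD\eta_x+\eta_x=0,\qquad \DD\eta_x=B_x-V_x\eta_x .
\end{equation}
We write $\Tm=\F_U(0,b)$, so that $\Tm U=(K(0,b)v,\eta)^T$.

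\section{Solitary waves and their linearization}\label{sec:waves}
For a solitary wave $Q$ of speed $c$ over depth $D$, put
\[
 \MM=c-\F_U(Q,D),\qquad \LL=\p_y\MM .
\]
The linearized equation in the moving frame is $r_t=\LL r$. In terms of the good unknowns $\zeta=r_1$ and $\theta=-\int_y^\infty r_2-Br_1$, formula \eqref{shape} turns $\LL$ into
\[
 \AAA(\zeta,\theta)=\big(((c-V)\zeta)_y+G\theta,\ (c-V)\theta_y-\ta\zeta\big).
\]
Set $Z^j_\mu=H^j_\mu\times H^{j+1/2}_\mu$. We use the following results from \cite[Theorems~3.1 and~5.1]{PS}.

\begin{theorem}[Pego and Sun]\label{thm:PS}
Let $D=1$.

\textup{(a)} Fix $n$. For small $\ve>0$ there is an even solitary wave of speed $(1-\ve^2)^{-1/2}$. Each component has the form $\ve^2\Theta^\ve(\ve y)$, where $\Theta^\ve\to\sech^2(\sqrt3\,y/2)$ in $H^n_{3/2}$ as $\ve\to0$. The wave depends smoothly on $\ve$.

\textup{(b)} Fix $\hat\alpha\in(0,\frac12]$ and put $\mu=\hat\alpha\ve$. For small $\ve$, the operator $\AAA$ with domain $Z^1_\mu$ generates a $C^0$ semigroup on $Z^0_\mu$. Zero is a discrete eigenvalue of algebraic multiplicity two. On its spectral complement, which consists of the states symplectically orthogonal to the translation and speed modes, the semigroup decays exponentially. The constants in this decay depend on $\ve$ and $\hat\alpha$.
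\end{theorem}

Part (a) is stated in \cite{PS} in a conformal coordinate. That coordinate differs from $y$ by $O(\ve)$, together with its derivatives, so the statement transfers. We take $n$ large in terms of $N$, and we use only finitely many derivatives in $\ve$. Other depths are obtained by scaling lengths by $D$ and velocities by $\sqrt D$.

The operator $\sigma\MM$ is symmetric and $\MM Q_y=0$. Hence the nonzero functional $\langle\cdot,\sigma Q\rangle$ vanishes on the range of $\LL$. This range contains the spectral complement and $Q_y=-\LL\p_cQ$. It follows that $\p_cH(Q,D)=c\langle\p_cQ,\sigma Q\rangle\ne0$. Thus $p=(E,D)$ is a valid parameter, and $c_E\ne0$. Put
\[
 \Xi_1=\sigma Q,\qquad \Xi_2=\sigma\int_{-\infty}^yQ_E .
\]
Differentiating \eqref{steady} and integrating by parts gives
\begin{equation}\label{modes}
\begin{gathered}
 \LL Q_y=0,\quad \LL Q_E=-c_EQ_y,\qquad
 \langle\LL r,\Xi_1\rangle=0,\quad \langle\LL r,\Xi_2\rangle=c_E\langle r,\Xi_1\rangle,\\
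 \langle Q_y,\Xi_1\rangle=0,\qquad \langle Q_E,\Xi_1\rangle=-\langle Q_y,\Xi_2\rangle=1/c .
\end{gathered}
\end{equation}
So the spectral projection $\Pi_p$ has range $\operatorname{span}(Q_y,Q_E)$, and its kernel is defined by $\langle r,\Xi_1\rangle=\langle r,\Xi_2\rangle=0$.

We now fix the decay rates. Let $\PP=[E_0/2,2E_0]\times[d_-,d_+]$, and let $\ve_-$ be the minimum of $\ve$ on $\PP$. Then $\ve\simeq\ve_-\simeq E_0^{1/3}$ on $\PP$. Set
\[
 \mu=\kappa\ve_-,\qquad \bar\mu=2\mu\sqrt{d_+/d_-}.
\]
Here $\kappa=\kappa(d)>0$ is so small that $5\bar\mu\le\ve_-/d_+$, and it is restricted once more in Lemma~\ref{lem:free}. After that $E_*$ is chosen small in terms of $d$ and $N$. In particular all the rates below are less than $\delta_0/2$. For $p\in\PP$, Theorem~\ref{thm:PS}(a) gives
\begin{equation}\label{decay}
 |Q_p|_{2N}\lesssim\mu^2e^{-5\bar\mu|y|},\qquad |\p_p^jQ_p|_{2N}\le Ce^{-5\bar\mu|y|}.
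\end{equation}

\section{Weighted energy estimates}\label{sec:high}
Let $N>20$. For a solution of \eqref{ww} put
\[
 \zeta_j=\p_x^j\eta,\qquad \theta_j=\p_x^{j-1}v-B\p_x^j\eta,\qquad
 \lambda=[U]_{20},\qquad \NN=[U]_N+|\theta_N|_{1/2},
\]
and $\|U\|_{N,w}^2=\int w^2\NN^2\,dx$. Throughout this section $\sup\lambda$ is small in terms of $d$. Then $\eta+b\ge d_-/2$ and $\frac12\le\ta\le2$.

We use the local existence theorem \cite[Theorem~4.16]{Lannes}. It states that data with $\|U_0\|_{N,1}<\infty$, $\inf(\eta+b)>0$ and $\inf\ta>0$ have a unique solution with $\|U\|_{N,1}$ bounded on some time interval. The length of the interval depends only on these three quantities and on $b$. We write the computations below for smooth functions. The usual Friedrichs regularization extends the resulting inequalities, in integrated form, to the stated regularity.

Given a $C^1$ path $X(t)$, set $y=x-X(t)$ and define the travel-time weight
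\begin{equation}\label{travel}
 w_X(t,x)=\exp\Big(\mu_1\int_{X(t)}^x\frac{dx'}{\sqrt{b(x')}}\Big),\qquad \mu_1=2\mu\sqrt{d_+}.
\end{equation}
Its logarithmic derivative in $x$ lies between $2\mu$ and $\bar\mu$.

\begin{proposition}[High-order bound]\label{prop:high}
Let $U_0$ satisfy \eqref{data}, and let $|X(0)|\le1$. Suppose that on $[0,T]\subset[0,S/h]$ the solution exists and
\begin{equation}\label{highhyp}
 \lambda\le C_0\mu^2e^{-5\bar\mu|y|}+Ch,\qquad \|U\|_{L^2}\le C,\qquad
 \frac{\dot X}{\sqrt{b(X)}}\ge1+\frac{\ve_-^2}{3}.
\end{equation}
If $E_0$ is small, and then $h$ is small, we have $\|U\|_{N,w_X}\le C$ and $\|U\|_{N,1}\le Ch^{-1/2}$ on $[0,T]$.
\end{proposition}

\subsection{The differentiated system}
\begin{lemma}\label{lem:quasi}
The pair $(\zeta,\theta)=(\zeta_N,\theta_N)$ solves
\begin{equation}\label{linsys}
 \DD\zeta-G\theta=f_1,\qquad \DD\theta+\ta\zeta=f_2,
\end{equation}
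with $|f_1|_0+|f_2|_{1/2}\lesssim(\lambda+h)\NN$.
\end{lemma}

\begin{proof}
\emph{The first equation.} Write $\p=\p_x$. The chain rule and \eqref{shape} give
\begin{equation}\label{dq}
 \p^Nq=K\p\theta_N+V\zeta_N+\rho .
\end{equation}
Here $\rho$ is a sum of derivatives of $q$, evaluated on arguments $\p^{n_i}U$ and $\p^{n_i}b$ with $n_i\ge1$ and $\sum n_i=N$. The argument $\p^NU$ does not occur. A term with only $b$-arguments is a derivative of $K$ applied to $v$. By \eqref{K2} its norm $|\cdot|_1$ is $\lesssim h|v|_0$.

In any other term let $\p^{n_1}U$ be the $U$-argument of highest order. Then $n_1\le N-1$, and the other $U$-arguments have order at most $N/2$. Insert $\p^{n_1}U$ as $(\dot\eta,\dot v)$ in \eqref{shape}, and let the remaining derivatives act on $K$, $B$ and $V$. By \eqref{K2} and \eqref{smooth}, the norm $|\cdot|_1$ of the term is bounded by
\[
 [U]_{n_1+1}\prod_{i\ge2}[U]_{n_i+10},
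\]
times one factor $h$ for each $b$-argument. The product runs over the other $U$-arguments. All indices are at most $N$. If two or more exceed $20$, their total excess is at most $N-20$. So \eqref{tame} applies with $l_0=20$. Each such term has at least two arguments, and therefore $|\rho|_1\lesssim(\lambda+h)[U]_N$. Since $\eta_t=-q_x$, the first equation holds with $f_1=-V_x\zeta_N-\rho_x$.

\emph{Regularity of the velocity.} By \eqref{dq} and \eqref{K2} with $l=-\frac12$, we have $|\p^Nq-V\zeta_N|_{1/2}\lesssim\NN$. Hence $|q|_N\lesssim\NN$. By \eqref{VB}, $(V,B)$ is a smooth function of $(\eta_x,v,q_x)$ that vanishes at zero. The chain rule and \eqref{tame} with $l_0=2$ give $|(\eta_x,V,B)|_{N-1}\lesssim\NN$. Now apply $\p^{N-1}$ to \eqref{VB}:
\begin{align*}
 \p^{N-1}V+\eta_x\p^{N-1}B&=\theta_N-\sum_{i=1}^{N-2}\tbinom{N-1}{i}\p^iB\,\p^{N-1-i}\eta_x,\\
 \eta_x\p^{N-1}V-\p^{N-1}B&=\p^Nq-V\zeta_N-\sum_{i=1}^{N-2}\tbinom{N-1}{i}\p^iV\,\p^{N-1-i}\eta_x .
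\end{align*}
By \eqref{tame} with $l_0=2$ and $n=N-1$, both sums are $\lesssim\NN$ in the norm $|\cdot|_1$. Solving the system shows that $W=(\eta,V,B)$ satisfies $|W|_{N-1/2}\lesssim\NN$.

\emph{The second equation.} Apply $\p^{N-1}$ to the first identity in \eqref{bern}, and use $\DD B=\ta-1$. This gives
\begin{align*}
 f_2&=[\p^{N-1},B]\DD\eta_x-[\p^{N-1},V]v_x+B[\p^{N-1},V]\eta_{xx}\\
 &=\sum_{i=1}^{N-1}\tbinom{N-1}{i}\big(\p^iB\,\p^{N-1-i}\DD\eta_x-\p^iV\,\theta_{N+1-i}\big).
\end{align*}
Substitute $\DD\eta_x=B_x-V_x\eta_x$ and $\theta_j=\p^{j-1}V+[\p^{j-1},B]\eta_x$. Then $f_2$ is a sum of products of two or three derivatives of $W$. Each factor has order at most $N-1$, and the total order is at most $N+1$. Estimate the highest factor in $|\cdot|_{1/2}$ and the others in $|\cdot|_1$. By \eqref{tame} with $l_0=4$ and $n=N-\frac12$, we get $|f_2|_{1/2}\lesssim|W|_4|W|_{N-1/2}\lesssim\lambda\NN$.
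\end{proof}

\subsection{The energy inequality}
For a weight $w$ define
\[
 \EE_w(\zeta,\theta)=\tfrac12\int\ta\,(w\zeta)^2\,dx+\tfrac12\langle G(w\theta),w\theta\rangle .
\]

\begin{lemma}\label{lem:energy}
Let $(\zeta,\theta)$ be any solution of \eqref{linsys} with $(w\zeta,w\theta)\in L^\infty_t(L^2\times H^{1/2})$, where $w$ is independent of time. Put $\mathsf n=|\zeta|_0+|\theta|_{1/2}$. Then
\[
 \EE_w'\lesssim\int w^2\big(\lambda\mathsf n+|f_1|_0+|f_2|_{1/2}\big)\mathsf n\,dx
 +\|w\zeta\|_{H^{-1/2}}\|w\theta\|_{H^{1/2}} .
\]
The last term is absent when $w=1$.
\end{lemma}

\begin{proof}
Put $\tilde\zeta=w\zeta$ and $\tilde\theta=w\theta$. These solve \eqref{linsys} with sources $\tilde f_1+(wGw^{-1}-G)\tilde\theta$ and $\tilde f_2$, where $\tilde f_1=wf_1+Vw'\zeta$ and $\tilde f_2=wf_2+Vw'\theta$. Let $\Theta$ be the harmonic extension of $\tilde\theta$ to $\Omega$ with $\p_n\Theta=0$ on the bottom. The domain is transported by the divergence-free field $\mathbf u$. The transport theorem and Green's formula therefore give
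\[
 \frac{d}{dt}\,\frac12\int_\Omega|\nabla\Theta|^2
 =\langle G\tilde\theta,\DD\tilde\theta\rangle-\int_\Omega\nabla\Theta\cdot(\nabla\mathbf u)\nabla\Theta .
\]
The two terms $\pm\langle G\tilde\theta,\ta\tilde\zeta\rangle$ in $\EE_w'$ cancel, and we are left with
\begin{align*}
 \EE_w'={}&\tfrac12\int(\ta_t+(V\ta)_x)\tilde\zeta^2\,dx+\langle\ta\tilde\zeta,\tilde f_1\rangle+\langle G\tilde\theta,\tilde f_2\rangle\\
 &-\int_\Omega\nabla\Theta\cdot(\nabla\mathbf u)\nabla\Theta+\langle\ta\tilde\zeta,(wGw^{-1}-G)\tilde\theta\rangle .
\end{align*}
By \eqref{smooth} and \eqref{K1}, both $|\ta_t+(V\ta)_x|$ and $|\nabla\mathbf u|$ are $\lesssim\lambda$. The harmonic conjugate of $\Theta$ solves \eqref{stream} with datum $\tilde\theta_x$. So \eqref{K1} bounds the local $L^2$ norm of $\nabla\Theta$ by $|\tilde\theta|_{1/2}$. Also $|G\tilde\theta|_{-1/2}\lesssim|\tilde\theta|_{1/2}$. Now use \eqref{loc1} for the first four terms and Lemma~\ref{lem:K} for the last.
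\end{proof}

By Lemma~\ref{lem:K} and interpolation,
\begin{equation}\label{equiv}
 \|U\|_{N,w}^2\simeq\EE_w(\zeta_N,\theta_N)+\|w\eta\|_{L^2}^2+\|wv\|_{H^{-1/2}}^2 .
\end{equation}
The two lemmas and \eqref{ww} thus give an exponential bound in time for $\|U\|_{N,w}$, for any bounded weight of small rate. Apply this to $w/(1+w/M)$, with $w=w_X(0,\cdot)$, and let $M\to\infty$. It follows that $\|U\|_{N,w_X}$ is finite on every compact interval on which the solution exists with $\lambda$ small.

\subsection{The energy ahead of the wave}
Let $\Omega_0=\{-b<\xi<0\}$, and let $\mathbf u^0$ be the velocity in $\Omega_0$ with datum $v$. With $w=w_X$ put
\[
 \HH=\tfrac12\int w^2\eta^2\,dx+\tfrac12\int_{\Omega_0}w^2|\mathbf u^0|^2 .
\]
By \eqref{K1} and the weak form of \eqref{stream}, $\HH\simeq\|w\eta\|_{L^2}^2+\|wv\|_{H^{-1/2}}^2$.

\begin{lemma}[Monotonicity]\label{lem:free}
Let $\kappa$ be small in terms of $d$, and let $h\le\mu^2$. Assume the last condition in \eqref{highhyp}. If $U_t+\p_x\Tm U=F$, then
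\[
 \HH'\le-\tfrac13\mu_1\ve_-^2\,\HH+C\HH^{1/2}\|wF\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The source contributes the last term, so take $F=0$. Let $\Upsilon$ be the harmonic extension of $\eta$ to $\Omega_0$ with $\p_n\Upsilon=0$ on the bottom. Then $\mathbf u^0_t=-\nabla\Upsilon$, and $\eta_t=u^0_2$ on $\xi=0$. Integration by parts gives
\begin{equation}\label{flux}
 \HH'=-\frac{2\mu_1\dot X}{\sqrt{b(X)}}\HH+2\mu_1\int_{\Omega_0}\frac{w^2}{\sqrt b}\,u^0_1\Upsilon .
\end{equation}
We claim that, with $C_1$ depending only on $d$,
\begin{equation}\label{sharp}
 \int_{\Omega_0}\frac{w^2}{b}\Upsilon^2\le(1+C_1\mu^2)\int w^2\eta^2\,dx .
\end{equation}
Put $\varpi=w^2/b$ and $Z=\frac12\varpi\,(b^2-(\xi+b)^2)\ge0$. On the top $Z=0$ and $-Z_\xi=w^2$. On the bottom $|\p_nZ|\lesssim h\varpi$. In the interior $|\Delta Z+\varpi|\lesssim\mu^2\varpi$. Green's formula for $Z$ and $\Upsilon^2$ reads
\[
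 \int_{\Omega_0}\big(2Z|\nabla\Upsilon|^2-\Upsilon^2\Delta Z\big)
 =\int w^2\eta^2\,dx-\int_{\xi=-b}\Upsilon^2\p_nZ .
\]
On the lower half of $\Omega_0$ we have $Z\simeq\varpi$. By the trace inequality the bottom integral is $\lesssim h\int_{\Omega_0}(\varpi\Upsilon^2+Z|\nabla\Upsilon|^2)$, so it can be absorbed. This proves \eqref{sharp}.

By Cauchy--Schwarz the last term in \eqref{flux} is at most $2\mu_1(1+C_1\mu^2)\HH$. Choose $\kappa$ with $C_1\kappa^2\le1/6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Let $w=w_X$ and $I=\|U\|_{N,w}^2$, and evaluate $\EE$ on $(\zeta_N,\theta_N)$. The weight $w$ is a fixed weight times a function of time. The derivative of that function contributes $-2\mu_1\dot Xb(X)^{-1/2}\EE_w\le-2\mu_1\EE_w$ to $\EE_w'$. By interpolation, $\|w\zeta_N\|_{H^{-1/2}}\le\mu^2I^{1/2}+C\HH^{1/2}$. Lemmas~\ref{lem:quasi} and~\ref{lem:energy} and \eqref{equiv} now give
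\[
 \EE_w'\le-2\mu_1\EE_w+(C_0\mu^2+Ch)I+C\HH\le-\frac{\mu}{C_0}I+C\HH .
\]
The last step holds for small $E_0$ and then small $h$, because $\mu_1\simeq\mu$.

Next apply Lemma~\ref{lem:free} with $F=-\p_x(\F(U,b)-\Tm U)$. By \eqref{smooth} and \eqref{highhyp},
\[
 |F|_0\lesssim\lambda^2\le Ce^{-10\bar\mu|y|}+Ch\lambda .
\]
Hence $\HH'\le-\HH/C+C(1+h^2I)$. For a large fixed $M$ and small $h$ we obtain $(\EE_w+M\HH)'\le-I/C+C$. Since $\EE_w+M\HH$ is comparable to $I$ and is bounded initially, $I\le C$.

For the constant weight, use $e^{-5\bar\mu|y|}\le w^2$. The same two lemmas give
\[
 \EE_1'\lesssim\int(\lambda+h)\NN^2\,dx\le CI+Ch(\EE_1+1).
\]
Gronwall's inequality on $[0,T]\subset[0,S/h]$ yields $\EE_1\le C/h$.
\end{proof}

\subsection{Uniform linear decay}
Theorem~\ref{thm:PS}(b) treats one wave at a time, in a weight tied to its width. We need a single weight and a single constant for all of $\PP$.

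\begin{proposition}\label{prop:semi}
For small $E_0$ there are $C,\beta>0$ such that, for all $p\in\PP$ and $t\ge0$,
\[
 \|e^{t\LL_p}(1-\Pi_p)f\|_{L^2_\mu}\le Ce^{-\beta t}\|f\|_{H^2_\mu}.
\]
\end{proposition}

\begin{proof}
We work in the good unknowns. On $\PP$ the ratio $\mu D/\ve$ lies in $[\alpha_0,\frac12]$, with $\alpha_0=\alpha_0(d)>0$. Apply Theorem~\ref{thm:PS}(b) at the two endpoint values of $\hat\alpha$, and call the resulting rates $\mu'$ and $\mu''$. The two semigroups agree on the intersection of their spaces. Indeed Lemma~\ref{lem:energy} and the equation for $\theta$ give uniqueness in the weight $(e^{-\mu'x}+e^{-\mu''x})^{-1}$. By complex interpolation of the weights, $e^{t\AAA_p}$ acts on $Z^0=Z^0_\mu$ and on $Z^1=Z^1_\mu$. For each fixed $p$ it decays exponentially in $Z^0$ on $\ker\Pi_p$.

Let $\mathbf z(t)=(\zeta,\theta)=e^{t\AAA_p}\mathbf z_0$ with $\mathbf z_0\in Z^1\cap\ker\Pi_p$. In the laboratory frame $(\zeta_x,\theta_x)$ solves \eqref{linsys}, with
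\[
 f_1=-(V_x\zeta)_x-V_x\zeta_x-\p_x\big(dK[(\eta_x,0)]\theta_x\big),\qquad f_2=-V_x\theta_x-\ta_x\zeta .
\]
By \eqref{decay} these sources have norm $\lesssim\mu^2\|\mathbf z\|_{Z^1}$ in $Z^0$. Let $\EE$ be the energy of $(\zeta_x,\theta_x)$ in the weight $e^{\mu(x-ct)}$. Then $\EE+\|\mathbf z\|_{Z^0}^2\simeq\|\mathbf z\|_{Z^1}^2$, and Lemma~\ref{lem:energy} gives
\[
 \EE'\le-2\mu c\,\EE+C_0\mu^2\|\mathbf z\|_{Z^1}^2+C\|\mathbf z\|_{Z^0}^2\le-\mu c\,\EE+C\|\mathbf z\|_{Z^0}^2 .
\]
Put $M_j=\sup_{t\le T}e^{\beta t}\|\mathbf z(t)\|_{Z^j}$. For small $\beta$ we obtain $M_1\le C(\|\mathbf z_0\|_{Z^1}+M_0)$, uniformly in $p$ and $T$.

Now fix $p_1\in\PP$, and take $\beta$ below its decay rate. We have $\|\AAA_p-\AAA_{p_1}\|_{Z^1\to Z^0}\le C|p-p_1|$ and $\|\Pi_{p_1}\mathbf z\|_{Z^0}\le C|p-p_1|\|\mathbf z\|_{Z^0}$. Duhamel's formula for $(1-\Pi_{p_1})\mathbf z$, with the semigroup at $p_1$, gives
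\[
 M_0\le C(p_1)\big(\|\mathbf z_0\|_{Z^0}+|p-p_1|M_1\big).
\]
For $p$ near $p_1$ the two bounds yield $M_1\le C(p_1)\|\mathbf z_0\|_{Z^1}$. Finitely many such neighborhoods cover $\PP$. Finally, the passage to good unknowns maps $H^2_\mu$ into $Z^1$, and its inverse maps $Z^1$ into $L^2_\mu$.
\end{proof}

\section{The core corrector and the shelf}\label{sec:shelf}
Fix a smooth cutoff $\chi$ with $\chi=1$ for $y\le-1$ and $\chi=0$ for $y\ge0$. To first order, a bottom of unit slope acts on the core through the force
\[
 f_p=cQ_D+\p_y\big(\F_b(Q,D)[y]\big),\qquad |f_p|_{N+20}\le Ce^{-9\mu|y|}.
\]
The derivative $\F_b$ is taken in the direction of the function $y\mapsto y$. The derivative $Q_D$ is taken at fixed energy.

\begin{lemma}[The corrector]\label{lem:corr}
The equation $\LL_p\Gamma_p=f_p$ has a solution
\begin{equation}\label{jump}
 \Gamma_p=P_p+\chi J_p,\qquad J_p=-c\,(c-\Cm_D)^{-1}\p_Dm(p),
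\end{equation}
where $P_p$ depends smoothly on $p\in\PP$ in $H^{N+1}_{3\mu}\cap H^{N+1}_{-3\mu}$.
\end{lemma}

\begin{proof}
\emph{Solvability.} Differentiating $H(Q_p,D)=E$ in $D$ gives $\langle cQ_D,\sigma Q\rangle=-H_b[1]$. By translation invariance, $H_b(Q(\cdot+\tau),D)[y+\tau]$ is independent of $\tau$. Its derivative at $\tau=0$ gives $\langle\sigma\F_b[y],Q_y\rangle+H_b[1]=0$. Therefore
\[
 \langle f_p,\Xi_1\rangle=-H_b[1]-\langle\sigma\F_b[y],Q_y\rangle=0 .
\]
This is the step that selects the adiabatic law. By \eqref{modes}, $\Pi_pf_p$ is a multiple of $Q_y$, so it lies in the range of $\LL_p$. So does $(1-\Pi_p)f_p$, by integration of the decaying semigroup. We normalize the solution by $\langle\Gamma_p,\Xi_2\rangle=0$.

\emph{Regularity.} Since $c-V$ is bounded below, the equation $\AAA(\zeta,\theta)=g$ expresses $\theta_y$ through $\zeta$ and $g$. It also expresses $\zeta_y$ through $\zeta$, $G\theta$ and $g$. So for $1\le l\le N+15$ the solutions in $Z^1_\mu$ with $g\in H^l_\mu$ lie in $H^{l+1}_\mu$. Written in good unknowns, the map $(\Gamma,\tau)\mapsto(\LL_p\Gamma+\tau Q_E,\langle\Gamma,\Xi_2\rangle)$ is therefore an isomorphism from $H^{l+1}_\mu\times\R$ to $H^l_\mu\times\R$. It is smooth in $p$. Hence $\Gamma_p$ is smooth in $p$ with values in $H^{N+10}_\mu$.

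\emph{The left tail.} Integration from $+\infty$ gives $\MM\Gamma_p=-\int_y^\infty f_p$. The operator $\MM_\infty=c-\F_U(0,D)$ acts on constants as the matrix $c-\Cm_D$, and $\int f_p=c\,\p_Dm$. With $J_p$ as in \eqref{jump},
\[
 \MM_\infty(\Gamma_p-\chi J_p)=-\int_y^\infty f_p-\MM_\infty(\chi J_p)+(\MM_\infty-\MM)\Gamma_p .
\]
The limits at $-\infty$ of the first two terms cancel. By \eqref{smooth} and \eqref{decay}, the right side lies in $H^{N+1}_{3\mu}\cap H^{N+1}_{-3\mu}$. The operator $\MM_\infty$ is a Fourier multiplier with determinant $c^2-\tanh(D\varsigma)/\varsigma$. The function $\tanh(D\varsigma)/\varsigma$ is the Fourier transform of a positive even kernel. So on the strip $|\operatorname{Im}\varsigma|\le3\mu$,
\[
 \Big|\frac{\tanh D\varsigma}{\varsigma}\Big|\le\frac{\tan3\mu D}{3\mu}\le D\Big(1+\frac{\ve^2}2\Big)<c^2 .
\]
The inverse multiplier is bounded and holomorphic on this strip. It thus acts consistently on $H^{N+1}_{\mu'}$ for $|\mu'|\le3\mu$, which proves the claim about $P_p$.
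\end{proof}

Define $\Gamma^s=d'(A(s))\Gamma_{p_0(s)}$, and define $P^s$ and $J^s$ in the same way. By \eqref{ode} and \eqref{jump},
\begin{equation}\label{RH}
 (A'-\Cm_{d(A)})J^s=-\frac{d}{ds}m(p_0(s)).
\end{equation}
This is the Rankine--Hugoniot condition for \eqref{acoustic}.

\begin{lemma}[The outer field]\label{lem:outer}
There is a smooth, compactly supported $\tilde R$ on $[0,S]\times\R$ with
\[
 \p_s\tilde R+\p_z(\Cm_{d(z)}\tilde R)=0,\qquad \tilde R(s,A(s))=J^s,\qquad \tilde R(0,z)=0\quad\text{for }z\le0 .
\]
\end{lemma}

\begin{proof}
The solution $A$ of \eqref{ode} is a diffeomorphism of $\R$. Use $s-A^{-1}(z)$ as a new time, and multiply the system by $\operatorname{diag}(1,d)$. The system becomes symmetric. The coefficient of the time derivative is $\left(\begin{smallmatrix}1&-d/c\\-d/c&d\end{smallmatrix}\right)$, which is positive because $c^2>d$. So we can solve it with data on the curve $z=A(s)$. These data are smooth and compactly supported in $z>0$. The statements about the support follow from the domain of dependence, the characteristic speeds being $\pm\sqrt d$.
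\end{proof}

Given $C^1$ functions $X$ and $E$, put $y=x-X(t)$, $p=(E,d(hX))$ and
\[
 \alpha=\dot X-c(p),\qquad \Lambda=|E-E_0|+|hX-A(ht)| .
\]
We assume that $p\in\PP$ and $\Lambda\le1$. The approximate solution is
\begin{equation}\label{ansatz}
 U_*=Q_p(y)+h\Sigma,\qquad \Sigma=P^{ht}(y)+\chi(y)\tilde R(ht,hx).
\end{equation}
Let $\omega=\exp(-3\mu\operatorname{dist}(y,[-L/h,0]))$, with $L$ large in terms of $S$. Then
\begin{equation}\label{envelope}
 |\Sigma|_N\le C\omega,\quad |\Sigma_x|_N\le C(e^{-3\mu|y|}+h\omega),\quad
 \|\omega\|_{L^2}\le Ch^{-1/2},\quad \|\omega\|_{L^2_\mu}\le C .
\end{equation}

\begin{proposition}[The residual]\label{prop:res}
We have $\p_tU_*+\p_x\F(U_*,b)=-\alpha Q_y+\dot EQ_E+\mathcal R$, where
\begin{equation}\label{res}
 |\mathcal R|_2\le Ch(h+\Lambda+|\alpha|)e^{-2\mu|y|}+Ch^3\omega .
\end{equation}
\end{proposition}

\begin{proof}
Write $\equiv$ for equality up to terms bounded as in \eqref{res}. A superscript $0$ denotes evaluation at $p_0(s)$, with $s=ht$. We use repeatedly that
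\begin{equation}\label{freeze}
 |b-D^0|_l+|\tilde R(s,h\cdot)-J^s|_l\le C(h\langle y\rangle+\Lambda),\qquad |p-p_0|\le C\Lambda .
\end{equation}
Direct differentiation of \eqref{ansatz} gives
\begin{equation}\label{r1}
 \p_tU_*\equiv-(c+\alpha)Q_y+\dot EQ_E+hc^0\big(d'(A)Q_D^0-\Gamma^s_y\big)+h^2\chi\tilde R_s .
\end{equation}
Next expand
\[
 \F(U_*,b)=\F(Q,b)+h\F_U(Q,b)\Sigma+h^2\int_0^1(1-\tau)\F_{UU}(Q+\tau h\Sigma,b)[\Sigma,\Sigma]\,d\tau .
\]
An $x$-derivative of the last term falls on $Q$, $\Sigma$ or $b$. By \eqref{envelope} the result is $\equiv0$. In the first term expand $b$ about $D=d(hX)$. Each derivative of $\F$ in $b$ carries a factor $|Q|_l$, so \eqref{steady} gives
\begin{equation}\label{r2}
 \p_x\F(Q,b)\equiv cQ_y+hd'(A)\,\p_y\big(\F_b(Q^0,D^0)[y]\big).
\end{equation}
For the second term write
\[
 \F_U(Q,b)\Sigma=\mathcal K+\chi\Tm\tilde R,\qquad
 \mathcal K=(\F_U(Q,b)-\Tm)\Sigma+\Tm P^s+[\Tm,\chi]\tilde R .
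\]
The commutator equals $(1-\chi)\Tm(\chi\tilde R)-\chi\Tm((1-\chi)\tilde R)$. Thus each term of $\mathcal K$ is localized like $e^{-3\mu|y|}$. Replace $(Q,b,\tilde R)$ by $(Q^0,D^0,J^s)$. This turns $\mathcal K$ into $\F_U(Q^0,D^0)\Gamma^s-\chi\Cm_{D^0}J^s$. By \eqref{smooth} and \eqref{freeze}, the change is $O((h+\Lambda)\langle y\rangle e^{-3\mu|y|})$ in $|\cdot|_3$.

The function $(\xi+b)\tilde R_2$ satisfies the boundary conditions of \eqref{stream} with $\eta=0$ and $v=\tilde R_2$. Its Laplacian is $O(h^2)$ with all derivatives, and it is supported in $|x|\le C/h$. By weighted elliptic regularity as in Lemma~\ref{lem:K},
\begin{equation}\label{shallow}
 |\chi(\Tm\tilde R-\Cm_b\tilde R)|_3\le Ch^2\omega .
\end{equation}
Since $h\chi'\Cm_b\tilde R\equiv h\chi'\Cm_{D^0}J^s$, we conclude that
\begin{equation}\label{r3}
 h\p_x\big(\F_U(Q,b)\Sigma\big)\equiv h\p_y\big(\F_U(Q^0,D^0)\Gamma^s\big)+h^2\chi\,\p_z(\Cm_d\tilde R).
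\end{equation}
Add \eqref{r1}, \eqref{r2} and \eqref{r3}. The terms of order $h$ sum to $h(d'(A)f_{p_0}-\LL_{p_0}\Gamma^s)=0$. The terms containing $\tilde R$ cancel by Lemma~\ref{lem:outer}.
\end{proof}

\section{Modulation, relative energy, and first exit}\label{sec:closure}
Increasing $k$, we may assume that $k\ge21$ and prove the second bound in \eqref{main2} in $W^{k-1,\infty}$. Choose $N$ with
\begin{equation}\label{N}
 (N-k-1)\nu\ge6(k+1).
\end{equation}
Put $r=U-U_*$, regarded as a function of $(t,y)$, and fit $X$ and $E$ by
\begin{equation}\label{orth}
 \langle r,\Xi_1\rangle=\langle r,\Xi_2\rangle=0 ,
\end{equation}
with $\Xi_i$ evaluated at $p$. The Jacobian of these conditions in $(X,E)$ consists of the pairings of $Q_y$ and $-Q_E$ with $\Xi_i$, up to an error $O(h+\|r\|_{L^2_\mu})$. It is uniformly invertible by \eqref{modes}. At $t=0$ and $(X,E)=(0,E_0)$ we have $U_*=Q_{(E_0,1)}$. The implicit function theorem and \eqref{data} therefore give $C^1$ parameters for a short time, with
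\begin{equation}\label{init}
 |X(0)|+|E(0)-E_0|+\|r(0)\|_{H^k}+\|r(0)\|_{H^k_\mu}\le Ch^2 .
\end{equation}
Until the end of the section we work on an interval $[0,T]\subset[0,S/h]$ on which the solution and the fitted parameters exist, and on which
\begin{equation}\label{boot}
 \|r\|_{H^k}\le h^{5/4},\qquad \|r\|_{H^k_\mu}\le h^{7/4},\qquad \Lambda\le h^{1/2}.
\end{equation}
By Proposition~\ref{prop:res},
\begin{equation}\label{req}
 r_t=\LL_pr+\alpha Q_y-\dot EQ_E+\mathcal G,
\end{equation}
where $\mathcal G=\alpha r_y-\mathcal R-\p_y[\F(U_*+r,b)-\F(U_*,b)-\F_U(Q,D)r]$. Estimates \eqref{smooth} and \eqref{boot} give
\begin{equation}\label{Gbound}
 |\mathcal G|_2\le|\mathcal R|_2+C(|\alpha|+h\langle y\rangle)|r|_k .
\end{equation}

\subsection{The parameters and the weighted remainder}
\begin{proposition}\label{prop:mod}
Under \eqref{boot}, for small $h$,
\begin{gather}
 |\alpha|+|\dot E|\le Ch^2,\qquad \Lambda\le Ch,\label{mod}\\
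 \|U\|_{N,1}\le Ch^{-1/2},\qquad \|r\|_{H^k_\mu}\le Ch^{2-\nu/2}.\label{weighted}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Modulation.} Differentiate \eqref{orth} in time. The terms $\langle\LL_pr,\Xi_i\rangle$ vanish by \eqref{modes}. The tests $\Xi_i$ and $\p_p\Xi_i$ remain in $L^2_{-\mu}$ after multiplication by $\langle y\rangle$. Also $|\dot p|\le|\dot E|+Ch(1+|\alpha|)$. So \eqref{res} and \eqref{Gbound} give
\[
 |\alpha|+|\dot E|\le Ch(h+\Lambda+|\alpha|)+C(|\alpha|+|\dot E|+h)h^{7/4}.
\]
Thus $|\alpha|+|\dot E|\le C(h^2+h\Lambda)$. By \eqref{ode}, $|\dot\Lambda|\le|\dot E|+h|\alpha|+Ch\Lambda$. Gronwall's inequality and \eqref{init} prove \eqref{mod}.

\emph{High norms.} The hypotheses \eqref{highhyp} follow from \eqref{decay}, \eqref{envelope}, \eqref{boot} and \eqref{mod}, since $c/\sqrt D\ge1+\ve^2/2$. Proposition~\ref{prop:high} gives the first bound in \eqref{weighted}. We have $e^{\mu y}\le1+w_X$ everywhere, and $e^{2\mu y}\le w_X$ for $y\ge0$. Hence it also gives
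\begin{equation}\label{highr}
 \|r\|_{H^{N-1}}+\|r\|_{H^{N-1}_\mu}\le Ch^{-1/2},\qquad \int_0^\infty e^{4\mu y}|r|_k^2\,dy\le C .
\end{equation}
Split the frequencies of $r$ and of $e^{\mu y}r$ at $h^{-\nu/(2k+2)}$. By \eqref{N} and \eqref{highr},
\begin{equation}\label{split}
 \|r\|_{H^k}\le C\big(h^{-\nu/2}\|r\|_{H^{-1}}+h^2\big),\qquad
 \|r\|_{H^k_\mu}\le C\big(h^{-\nu/2}\|r\|_{L^2_\mu}+h^2\big).
\end{equation}

\emph{Local decay.} Let $L_h=\log^2(1/h)$. Use \eqref{boot} for $y\le L_h$ and the second bound in \eqref{highr} for $y\ge L_h$. This gives
\[
 \big\|\langle y\rangle e^{\mu y}|r|_k\big\|_{L^2}\le CL_hh^{7/4}+Ce^{-\mu L_h/2}\le Ch .
\]
By \eqref{res}, \eqref{Gbound} and \eqref{mod}, the source $\alpha Q_y-\dot EQ_E+\mathcal G$ is therefore $O(h^2)$ in $H^2_\mu$. Fix $t\le T$, and write \eqref{req} on $[0,t]$ with the frozen generator $\LL_{p(t)}$. Since $|\dot p|\le Ch$, the additional source satisfies
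\[
 \|(\LL_{p(\tau)}-\LL_{p(t)})r(\tau)\|_{H^2_\mu}\le Ch(t-\tau)h^{7/4}.
\]
By \eqref{orth}, $r(t)=(1-\Pi_{p(t)})r(t)$. Duhamel's formula and Proposition~\ref{prop:semi} yield
\[
 \|r(t)\|_{L^2_\mu}\le Ch^2+C\int_0^te^{-\beta(t-\tau)}\big(h^2+h^{11/4}(t-\tau)\big)\,d\tau\le Ch^2 .
\]
The second bound in \eqref{weighted} now follows from \eqref{split}.
\end{proof}

\subsection{The relative energy}
We suppress $b$ from the notation, and define
\[
 Y=H(U)-H(U_*)-\langle H'(U_*),r\rangle .
\]

\begin{proposition}\label{prop:rel}
Under \eqref{boot}, for small $h$, we have $\|r\|_{H^k}\le Ch^{3/2-\nu}$.
\end{proposition}

\begin{proof}
Let $M=\sup_{[0,T]}\|r\|_{H^k}$, and let $\mathcal R_*=\p_tU_*+\p_x\F(U_*)$ be the full residual. In the laboratory frame $U_t=-\p_x\sigma H'(U)$. Conservation of $H$ and the skew symmetry of $\p_x\sigma$ give
\begin{align*}
 Y'&=-\langle H''(U_*)r,\p_tU_*\rangle-\langle\p_x\F(U_*),H'(U)-H'(U_*)\rangle\\
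 &=\langle\p_tU_*,H'(U)-H'(U_*)-H''(U_*)r\rangle-\langle\mathcal R_*,H'(U)-H'(U_*)\rangle .
\end{align*}
By \eqref{r1}, \eqref{res} and \eqref{mod},
\[
 |\p_tU_*|_0\le C(e^{-2\mu|y|}+h^2),\qquad |\mathcal R_*|_0\le C(h^2e^{-2\mu|y|}+h^3\omega).
\]
By \eqref{smooth}, the second factors in the two pairings are $\lesssim|r|_8^2$ and $\lesssim|r|_8$ in the norm $|\cdot|_0$. Hence
\[
 |Y'|\le C\big(\|r\|_{H^k_\mu}^2+h^2M^2+h^2\|r\|_{H^k_\mu}+h^{5/2}M\big)\le C(h^{4-\nu}+h^{5/2}M).
\]
Since $Y(0)=O(h^4)$, we get $|Y|\le C(h^{3-\nu}+h^{3/2}M)$ on $[0,T]$.

On the other hand, $Y=\int_0^1(1-\tau)\langle H''(U_*+\tau r)r,r\rangle\,d\tau$, and $|U_*+\tau r|_8\le C(e^{-2\mu|y|}+h)$. Replacing the Hessian by $H''(0)$ therefore costs at most $C(\|r\|_{H^k_\mu}^2+hM^2)\le Ch^{7/2}$. By Lemma~\ref{lem:K},
\[
 \langle H''(0)r,r\rangle=\|r_1\|_{L^2}^2+\langle K(0,b)r_2,r_2\rangle\gtrsim\|r\|_{H^{-1}}^2 .
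\]
With \eqref{split} this gives $M^2\le Ch^{-\nu}(h^{3-\nu}+h^{3/2}M)$. Hence $M\le Ch^{3/2-\nu}$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:main}]
By \eqref{init}, the bounds \eqref{boot} hold strictly at $t=0$. The quantities in them are continuous in time, by \eqref{ww} and the remark following \eqref{equiv}. Since $\nu<1/4$, Propositions~\ref{prop:mod} and~\ref{prop:rel} improve all three bounds for small $h$. Their constants do not depend on $T$. As long as \eqref{boot} holds we also have $\|U\|_{N,1}\le Ch^{-1/2}$, $\eta+b\ge d_-/2$ and $\ta\ge\frac12$. So the local existence theorem continues the solution, and the implicit function theorem continues the fit. Hence we may take $T=S/h$, and on the whole interval
\begin{equation}\label{final}
 \|U-U_*\|_{H^k}\le Ch^{3/2-\nu},\qquad \|U-U_*\|_{H^k_\mu}\le Ch^{2-\nu/2}.
\end{equation}
Estimate \eqref{main1} follows from \eqref{mod}. Since $U-Q_p=h\Sigma+r$, estimate \eqref{main2} follows from \eqref{envelope} and \eqref{final}.
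\end{proof}

\section{The macroscopic radiation profile}\label{sec:radiation}
Recall that
\[
 R_h(s,z)=h^{-1}\big[U(t,x)-Q_{p(t)}(x-X(t))\big],\qquad (t,x)=(s/h,z/h).
\]

\begin{theorem}[The shelf and the reflected wave]\label{thm:shelf}
Equation \eqref{acoustic} has a unique distributional solution in $C([0,S];L^2)$, namely $R=\mathbf 1_{\{z<A(s)\}}\tilde R$. Under the hypotheses of Theorem~\ref{thm:main}, for $0\le s\le S$,
\[
 \|R_h(s)-R(s)\|_{L^2}\le C\sqrt h,\qquad
 \sup_{|z-A(s)|\ge Ch\log(1/h)}|R_h(s,z)-R(s,z)|\le Ch^{1/2-\nu}.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:outer}, the function $\mathbf 1_{\{z<A(s)\}}\tilde R$ vanishes at $s=0$. Applying the left side of \eqref{acoustic} to it gives $(A'-\Cm_{d(A)})J^s\delta_{A(s)}$. By \eqref{RH} this is the required source. The homogeneous system is symmetrizable with smooth coefficients, so the solution is unique.

By \eqref{ansatz},
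\[
 R_h-R=P^s(y)+\big(\chi(y)-\mathbf 1_{\{x<A(s)/h\}}\big)\tilde R+h^{-1}r .
\]
Since $|X-A/h|\le C$, the first two terms are $O(e^{-3\mu|y|})$. Their norm in $L^2_z$ is therefore $O(\sqrt h)$. By \eqref{final}, the last term is $O(h^{1-\nu})$ in $L^2_z$ and $O(h^{1/2-\nu})$ uniformly.
\end{proof}

\begin{corollary}[Energy loss and sharpness]\label{cor:loss}
Assume in addition that $A(S)$ lies to the right of the support of $d-1$. Then
\begin{gather}
 E(S/h)=E_0-h\EE_{\rm rad}+O(h^{2-\nu}),\label{loss}\\
 \|U(S/h)-Q_{p(S/h)}(\cdot-X(S/h))\|_{L^2}=\sqrt h\,\|R(S)\|_{L^2}+O(h).\label{defect}
\end{gather}
Here, with $D=d(A(s))$, $c=A'(s)$ and $J^s$ given by \eqref{RH},
\begin{equation}\label{Erad}
 \EE_{\rm rad}=\frac12\int(R_1^2+dR_2^2)(S,z)\,dz
 =\int_0^S\Big[\frac c2\big((J^s_1)^2+D(J^s_2)^2\big)-DJ^s_1J^s_2\Big]ds .
\end{equation}
If $d\not\equiv1$ and $E_*$ is small enough, then $\EE_{\rm rad}>0$, and in particular $R(S)\ne0$.
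\end{corollary}

\begin{proof}
Formula \eqref{defect} is Theorem~\ref{thm:shelf} in the variable $x$. Behind the core,
\[
 \p_s\tfrac12(R_1^2+dR_2^2)+\p_z(dR_1R_2)=0 .
\]
Integrating this over $z<A(s)$, and then in $s$, proves the second equality in \eqref{Erad}. The integrand there is at least $\frac12(c-\sqrt D)((J^s_1)^2+D(J^s_2)^2)$. So $\EE_{\rm rad}>0$ unless $m(p_0(s))$ is constant. By \eqref{smallE}, $m_1(E_0,d_-)\ne m_1(E_0,d_+)$ for small $E_0$ when $d_-<d_+$. The path $p_0$ visits both depths, which proves positivity.

At $t=S/h$ we have $P^S=0$, and $\tilde R(S,\cdot)$ vanishes near $A(S)$. For small $h$, therefore, $U_*=Q_p+hR(S,h\cdot)$. The core is at distance at least $1/(Ch)$ from the supports of $R(S,h\cdot)$ and $b-1$. By \eqref{smooth} and \eqref{decay} its interactions with both are exponentially small. The cubic part of $H(hR)$ is $O(h^2)$, and \eqref{shallow} evaluates the quadratic part. Thus
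\[
 H(U_*)=E(S/h)+h\EE_{\rm rad}+O(h^2).
\]
By \eqref{envelope} and \eqref{final},
\[
 |\langle H'(U_*),r\rangle|\le C\big(\|r\|_{H^k_\mu}+\sqrt h\,\|r\|_{H^k}\big)\le Ch^{2-\nu},\qquad |Y|\le Ch^{3-2\nu}.
\]
Finally $H(U)=H(U_0)=E_0+O(h^2)$ by \eqref{data}. The definition of $Y$ now gives \eqref{loss}.
\end{proof}

\smallskip\noindent\emph{Further questions.}\enspace
The amplitude is small for two reasons. Theorem~\ref{thm:PS} requires it, and Section~\ref{sec:high} uses it to let the damping of order $\mu$ dominate coefficients of order $\mu^2$. Large waves would require a linear stability theorem and a weight adapted to the strain in the core. The depth stays bounded below here, so run-up and breaking are not covered. Over a periodic bottom, \eqref{loss} suggests a loss of order one after a time $h^{-2}$. Reaching that time would require control of the nonlinear evolution of the shelf.

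\end{document}
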